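\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\ce}{\mathcal E}
\newcommand{\ch}{\mathcal H}
\newcommand{\cj}{\mathcal J}
\newcommand{\bx}{\mathbf X}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hs}{\mathrm{HS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Flows of non-commutative rough equations]{On the flows generated by non-commutative rough differential equations}
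\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a continuity theorem of Lyons' type in an arbitrary tracial von Neumann algebra, with no filtration and no adaptedness condition. It shows that equations driven by a free or $q$-Brownian motion generate global flows of homeomorphisms of the non-commutative $L^2$ space, and that their Wong--Zakai approximations converge uniformly over all initial conditions, anticipating or not. For the Hermitian Brownian motion, it gives pathwise estimates independent of the dimension. The flows lose integrability at a linear rate, and this loss is unavoidable. Finally, Brownian regularity is the exact threshold: for the free fractional Brownian motion, the anticipating Wong--Zakai theorem holds if and only if $H\geq\frac12$.
\end{abstract}

\maketitle

\section{Introduction}

What distinguishes rough paths theory \cite{lyons} from It\^o's calculus is that it needs no filtration. Once a path and its L\'evy area are given, the differential equation is solved for all initial conditions at once, forwards and backwards in time, and the solution depends continuously on the data. Stochastic flows, anticipating equations and approximation theorems then follow from one deterministic statement (see \cite{CFV,FV}).

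\smallskip

It is natural to ask for such a statement in non-commutative probability, where the basic equation is
\begin{equation}\label{eq:intro}
dY_t=\sum\nolimits_i f_i(Y_t)\cdot dX_t\cdot g_i(Y_t)
\end{equation}
and $X$ is, for instance, a free Brownian motion in a von Neumann algebra $\ca$. In terms of random matrices, the question is whether the pathwise theory survives when the dimension tends to infinity.

\smallskip

The It\^o calculus for (\ref{eq:intro}) is due to Biane and Speicher \cite{BS}. Capitaine and Donati-Martin \cite{CD} and Victoir \cite{victoir} constructed a L\'evy area in the spatial tensor product, but Deya and Schott \cite{DS} showed that this topology is too weak for (\ref{eq:intro}). They introduced instead the \emph{product L\'evy area}, which amounts to the operator
\begin{equation}\label{eq:area}
\bx_{st}[b]=\int_s^t (X_u-X_s)\,b\,dX_u,
\end{equation}
and built on it a solution theory in operator norm, later applied to the $q$-Brownian motion with $q\in[0,1)$ in \cite{DSq}. However, their area is defined only for $b$ in the past algebra $\ca_s$. The theory is therefore an adapted one, and it produces no flow on the whole space.

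\smallskip

To our knowledge, this restriction has been lifted only at the cost of other ones. Chandra, Hairer and Peev \cite{CHP} allow non-adapted initial conditions for every $q\in(-1,1)$, but in a smaller Banach algebra, with analytic coefficients and locally in time. In a fixed matrix algebra the classical theory applies \cite{deya}, and Gao and Liu \cite{GL} study the resulting flows. They require (\ref{eq:area}) to be bounded on the whole of $\ca$, which we shall see is false for the free Brownian motion. The general $L^p$ theory of Jekel, Kemp and Nikitopoulos \cite{JKN} concerns adapted solutions.

\smallskip

The present paper answers the question in three parts.

\smallskip

\noindent
\textbf{1)} \emph{A deterministic theorem} (Theorems \ref{th:flow} and \ref{th:cont}). If the product area acts on $L^p(\ca)$ with a norm of order $\max(p,\frac{p}{p-1})|t-s|$, then (\ref{eq:intro}) generates a global flow of bi-H\"older homeomorphisms of the self-adjoint part of $L^2(\ca)$, which depends continuously on $(X,\bx)$. At time $t$, the flow is Lipschitz from $L^p$ to $L^r$ when $\frac1r=\frac1p+Ct\le1$. No constant depends on the algebra.

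\smallskip

\noindent
\textbf{2)} \emph{Applications} (Theorems \ref{th:q} and \ref{th:matrix}). The hypothesis holds for the $q$-Brownian motion, for every $q\in(-1,1)$. It also holds for the $N\times N$ Hermitian Brownian motion, with constants independent of $N$, on an event of probability at least $1-e^{-N}$. On this event the Wong--Zakai approximations converge at a dimension-free rate, even if the initial matrices are chosen with full knowledge of the noise.

\smallskip

\noindent
\textbf{3)} \emph{Optimality} (Theorems \ref{th:loss} and \ref{th:fbm}). For the free Brownian motion, bounded initial conditions may give unbounded solutions, and a loss of integrability proportional to $t$ does occur. For the free fractional Brownian motion with $H\in(\frac14,\frac12)$, although the integrals $\int P(X)\,dX\,Q(X)$ exist \cite{DSf}, there are a smooth system and a bounded initial condition for which the Wong--Zakai approximations do not even converge in law. So the threshold of the pathwise theory is $\frac12$, instead of the classical value $\frac14$ of \cite{CQ}.

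\smallskip

Our main tool is a sewing lemma for maps that lose integrability (Lemma \ref{lem:sewing}). It combines the discrete approach of Davie \cite{davie}, in the form developed for flows by Bailleul \cite{bailleul} and Brault and Lejay \cite{BL}, with an idea from fluid mechanics. Linear growth of $L^p$ norms is the condition behind Yudovich's uniqueness theorem \cite{yudovich}, and a loss proportional to time appears in the estimates of Bahouri and Chemin \cite{BC}, as it does in Ovsyannikov's method for scales of Banach spaces.

\smallskip

Section \ref{sec:setting} fixes the framework. Section \ref{sec:flow} contains the deterministic theory, which is applied in Section \ref{sec:appli}. Section \ref{sec:limits} presents the counterexamples and two remaining questions.

\section{Non-commutative $L^p$ spaces and vector fields}\label{sec:setting}

\subsection{The $L^p$ scale}
Let $\ca$ be a von Neumann algebra with a faithful normal tracial state $\vp$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the norm of $L^p=L^p(\ca,\vp)$, and $\re a=\frac12(a+a^*)$. The subscript $sa$ refers to self-adjoint elements. It is convenient to set
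$$|a|_\theta:=\|a\|_{1/\theta}\in[0,\infty],\qquad \theta\in[0,1],\ a\in L^2 .$$
This quantity is non-increasing and log-convex in $\theta$, and lower semicontinuous in $a\in L^2$. H\"older's inequality reads $|ab|_{\theta+\theta'}\le|a|_\theta|b|_{\theta'}$. The norm of a tuple is the maximum of the norms of its components.

For $p\in(1,\infty)$, set $p^*:=\max(p,\frac p{p-1})$. If $T$ is an operator on $L^2$, then $\|T\|_{p\to p}$ is the best constant $c$ such that $\|Tb\|_p\le c\|b\|_p$ on $L^2\cap L^p$. By interpolation,
\begin{equation}\label{eq:RT}
\|T\|_{p\to p}\le \|T\|_{2\to2}^{2/p^*}\,\max\big(\|T\|_{1\to1},\|T\|_{\infty\to\infty}\big)^{1-2/p^*}.
\end{equation}
We refer to \cite{PX} for these facts.

\subsection{Vector fields}\label{subsec:fields}
Fix $d,m\ge1$. Our state space is $\ce:=(L^2_{sa})^m$. A \emph{word} in $y\in\ce$ is a product of unitaries $e^{\imath\xi y^{j}}$, $\xi\in\R$.

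\begin{definition}\label{def:field}
A \emph{vector field} is a map $V:\ce\times\ca_{sa}^d\to\ca_{sa}^m$ each component of which is the real part of a finite sum of terms
\begin{equation}\label{eq:field}
\int_{\R^n} e^{\imath\xi_1y^{j_1}}\cdots e^{\imath\xi_ry^{j_r}}\;x^i\;e^{\imath\xi_{r+1}y^{j_{r+1}}}\cdots e^{\imath\xi_ny^{j_n}}\,\sigma(d\xi),
\end{equation}
where $\sigma$ is a complex measure with $\int(1+|\xi|)^3\,|\sigma|(d\xi)<\infty$. It is \emph{smooth} if the measures have moments of all orders.
\end{definition}

We fix $V$, together with such a representation, and study the system
\begin{equation}\label{eq:main}
dY_t=V(Y_t,dX_t),\qquad t\in[0,1].
\end{equation}
This includes the equations (\ref{eq:intro}) solved in \cite{DS}, where $f_i,g_i$ are Fourier transforms of measures with three moments. Other bounded time intervals reduce to $[0,1]$ by scaling.

For $a,z\in L^2_{sa}$ we have Duhamel's formula
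\begin{equation}\label{eq:duh}
e^{\imath\xi(a+z)}-e^{\imath\xi a}=\imath\xi\int_0^1e^{\imath\al\xi(a+z)}\,z\,e^{\imath(1-\al)\xi a}\,d\al ,
\end{equation}
which follows from the bounded case by spectral truncation. Here and below, integrals are taken in $L^2$. With $\Delta_zF(y):=F(y+z)-F(y)$, the formula gives
\begin{equation}\label{eq:exp}
|\Delta_ze^{\imath\xi y^j}|_\theta\le|\xi|\,|z|_\theta,\qquad |\Delta_z\Delta_{z'}e^{\imath\xi y^j}|_{\theta+\theta'}\le\xi^2\,|z|_\theta|z'|_{\theta'} .
\end{equation}
In particular $V(\cdot,x)$ is Lipschitz on $\ce$, so (\ref{eq:main}) is a well-posed ordinary equation when $X$ is piecewise linear.

\section{Rough equations without filtration}\label{sec:flow}

We fix $\ga\in(\frac13,\frac12)$ and write $X_{st}:=X_t-X_s$. In this section, $C$ denotes constants depending only on $\ga$ and on the representation of $V$.

\subsection{Heuristic considerations}
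Over a time step $h$, the linearized equation involves multiplication by elements $\bx_{st}[b]$ with $b$ bounded. Their $L^{1/\eta}$ norm is of order $h/\eta$, so this multiplication maps $L^{1/\theta}$ to $L^{1/(\theta+\eta)}$ with norm $h/\eta$. Each step thus costs some integrability, and there are arbitrarily many steps. But the ratio $h/\eta$ is unchanged when the time and the loss are divided in the same proportions. We shall use this ratio, instead of $h$, as the small parameter of the sewing argument.

\subsection{The product L\'evy area on $L^p$}

\begin{definition}\label{def:rough}
Let $K\ge1$. A \emph{$K$-rough path} consists of a path $X:[0,1]\to\ca_{sa}^d$ and bounded operators $\bx^{ij}_{st}$ on $L^2$ such that, for all $s,u,t\in[0,1]$ and $1\le i,j\le d$:

\smallskip\noindent
(i) $(\bx^{ij}_{st}-\bx^{ij}_{su}-\bx^{ij}_{ut})[b]=X^i_{su}\,b\,X^j_{ut}$ for every $b\in L^2$ (Chen's identity);

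\smallskip\noindent
(ii) $\|X_{st}\|\le(K|t-s|)^\ga$ whenever $K|t-s|\le1$;

\smallskip\noindent
(iii) $\|\bx_{st}\|_{p\to p}\le(Kp^*|t-s|)^{2\ga}$ whenever $1<p<\infty$ and $Kp^*|t-s|\le1$.

\smallskip\noindent
The distance between two rough paths is
$$\rho(X,\tilde X):=\sup_{s\le t}\big(\|X_{st}-\tilde X_{st}\|+\|\bx_{st}-\tilde\bx_{st}\|_{2\to2}\big).$$
\end{definition}

It is enough to check these conditions for ordered times, at the price of replacing $K$ by $3K$: one then sets $\bx^{ij}_{ts}[b]:=X^i_{st}bX^j_{st}-\bx^{ij}_{st}[b]$. The conditions are stable under limits for $\rho$. By Chen's identity, each $\bx_{st}$ is bounded on each $L^p$, $1<p<\infty$. Taking $\frac1p=\theta+\frac\eta2$ in (iii), so that $p^*\le 2/\eta$, we get
\begin{equation}\label{eq:arealoss}
|\bx_{st}[b]|_{\theta+\eta}\le(2K|t-s|/\eta)^{2\ga}\,|b|_\theta\qquad\text{if }\ 2K|t-s|\le\eta\le1-\theta .
\end{equation}

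By (\ref{eq:duh}), the derivative $DV(y,x')[V(y,x)]$ of $V(\cdot,x')$ at $y$ in the direction $V(y,x)$ is a finite sum of integrals of terms $a\,x^i\,b\,x'^j\,c$ and $a\,x'^j\,b\,x^i\,c$, where $a,b,c$ are words in $y$. The measures involved have finite second moments. Replace these terms by $a\,\bx^{ij}_{st}[b]\,c$ and $a\,\bx^{ij}_{st}[b^*]^*\,c$ respectively, take the real part, and call the result $W_{st}(y)$. Then set
$$V_{st}(y):=V(y,X_{st}),\qquad \nu_{st}:=V_{st}+W_{st},\qquad \mu_{st}:=\id+\nu_{st}:\ \ce\to\ce .$$
Chen's identity becomes
\begin{equation}\label{eq:chenW}
W_{st}-W_{su}-W_{ut}=DV_{ut}[V_{su}].
\end{equation}
Following Davie \cite{davie}, we call a path $Y$ in $\ce$ a \emph{solution} of (\ref{eq:main}) if, for some $a>1$,
$$\|Y_t-\mu_{st}(Y_s)\|_2=O(|t-s|^a)\quad\text{uniformly as }t-s\downarrow0 .$$

\begin{remark}\label{rk:basic}
A piecewise linear path will always be endowed with the area $\bx^{ij}_{st}[b]=\int_s^tX^i_{su}\,b\,dX^j_u$. By Taylor expansion, the solution of the ordinary equation is then a solution in the above sense, with $a=3$.

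Drift terms are covered too. Indeed, one may adjoin to a $K$-rough path the component $X^0_t=t1$, with $\bx^{i0}_{st}[b]=\int_s^tX^i_{su}b\,du$ and $\bx^{0j}_{st}[b]=\int_s^tbX^j_{ut}\,du$. The result is $K$-rough, and distances are at most doubled.
\end{remark}

\subsection{Construction of the flow}

\begin{theorem}\label{th:flow}
Let $(X,\bx)$ be a $K$-rough path. For all $s\in[0,1]$ and $y\in\ce$, Equation (\ref{eq:main}) has a unique solution $t\mapsto\Phi_{st}(y)$ on $[s,1]$ starting from $y$. The maps $\Phi_{st}$ are homeomorphisms of $\ce$, and $\Phi_{ut}\circ\Phi_{su}=\Phi_{st}$. Moreover, for all $y,y'\in\ce$:

\smallskip\noindent
(i) $\|\Phi_{st}(y)-y\|_p\le1+CKp(t-s)$ for $1\le p<\infty$;

\smallskip\noindent
(ii) $|\Phi_{st}(y)-\Phi_{st}(y')|_{\theta+\eta}\le2\,|y-y'|_\theta$ whenever $\theta\ge0$ and $CK(t-s)\le\eta\le1-\theta$;

\smallskip\noindent
(iii) with $\al:=e^{-CK(t-s)}$,
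$$\|\Phi_{st}(y)-\Phi_{st}(y')\|_2\le 2\al^{-1}\max\big(\|y-y'\|_2,\|y-y'\|_2^{\al}\big).$$
The inverse maps satisfy the same bounds. The constant $C$ depends only on $V$ and $\ga$.
\end{theorem}

The proof rests on two lemmas. For $F:\ce\to\ce$ and $\eta\in(0,1]$, let $[F]_{0,\eta}$, $[F]_{1,\eta}$, $[F]_{2,\eta}$ be the best constants in
\begin{gather*}
|F(y)|_\eta\le[F]_{0,\eta},\qquad|\Delta_zF(y)|_{\theta+\eta}\le[F]_{1,\eta}|z|_\theta,\\
|\Delta_z\Delta_{z'}F(y)|_{\theta+\theta'+\eta}\le[F]_{2,\eta}|z|_\theta|z'|_{\theta'},
\end{gather*}
where $y,z,z'\in\ce$ and $\theta,\theta'\ge0$ are arbitrary, provided that the index on the left is at most $1$. We call $\eta$ the \emph{loss}, and we set $[F]_\eta:=\max([F]_{0,\eta},[F]_{1,\eta})$.

\begin{lemma}\label{lem:step}
Let $s,u,t$ lie, in any order, in an interval of length $h$, and assume that $x:=Kh/\eta\le\frac16$. Then, with $E_{sut}:=\mu_{ut}\circ\mu_{su}-\mu_{st}$,
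$$[\nu_{st}]_{k,\eta}\le Cx^\ga\quad(k=0,1,2),\qquad[E_{sut}]_\eta\le Cx^{3\ga}.$$
\end{lemma}

\begin{proof}
The integrands defining $V_{st}$ and $W_{st}$ are multilinear in the unitaries $e^{\imath\xi y^j}$. Expand their first and second differences by the discrete Leibniz rule, and apply (\ref{eq:exp}), H\"older's inequality and (\ref{eq:arealoss}). Each difference costs one moment of the measure, and two moments are available. As soon as $x\le\frac12$, we obtain
\begin{equation}\label{eq:VW}
[V_{st}]_{k,\eta}\le Cx^\ga,\qquad[W_{st}]_{k,\eta}\le Cx^{2\ga},\qquad k=0,1,2.
\end{equation}

Now write $\nu=\nu_{su}(y)$, which belongs to every $L^p$ with $p<\infty$. By (\ref{eq:chenW}),
\begin{multline*}
E_{sut}(y)=\big\{V_{ut}(y+\nu)-V_{ut}(y)-DV_{ut}(y)[\nu]\big\}\\
+DV_{ut}(y)[W_{su}(y)]+\big\{W_{ut}(y+\nu)-W_{ut}(y)\big\}.
\end{multline*}
By (\ref{eq:duh}), these three terms are sums of integrals, against measures with a finite first moment, of the following respective expressions:
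\begin{itemize}
\item a product of unitaries, one component of $X_{ut}$ and two components of $\nu$;
\item a product of unitaries, one component of $X_{ut}$ and one component of $W_{su}(y)$;
\item $a\,\bx^{ij}_{ut}[b]\,c$ or $a\,\bx^{ij}_{ut}[b^*]^*c$, where $a,b,c$ are products of unitaries, and one of the three also contains a component of $\nu$.
\end{itemize}
The unitaries have the form $e^{\imath\zeta y^j}$ or $e^{\imath\zeta(y+\nu)^j}$. Each expression contains at most two occurrences of $\nu$, $W$ or $\bx$, and we allow a loss $\eta/3$ for each occurrence. Then (\ref{eq:arealoss}) and (\ref{eq:VW}) give $[E_{sut}]_{0,\eta}\le Cx^{3\ga}$.

To bound $\Delta_zE_{sut}$, use the Leibniz rule again. If the difference falls on $\nu$ or $W_{su}$, apply (\ref{eq:VW}) with $k=1$. If it falls on a unitary, use the last third of the loss:
$$|\Delta_ze^{\imath\zeta(y+\nu_{su}(y))^j}|_{\theta+\eta/3}\le|\zeta|\,(1+[\nu_{su}]_{1,\eta/3})\,|z|_\theta\le C|\zeta|\,|z|_\theta .$$
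After integration, all the terms are bounded by $Cx^{3\ga}|z|_\theta$ in the norm $|\cdot|_{\theta+\eta}$.
\end{proof}

For $s\le t$ in $2^{-n}\mathbb Z\cap[0,1]$, let $\Phi^n_{st}$ be the composition of the maps $\mu_{u,u+2^{-n}}$ along the grid from $s$ to $t$, and set $R^n_{st}:=\Phi^n_{st}-\mu_{st}$.

\begin{lemma}[Sewing with loss]\label{lem:sewing}
There exist $L,\ep_0>0$, depending only on $V$ and $\ga$, such that for all $n$, all grid points $s\le t$ and all $\eta\in(0,1]$ with $x:=K(t-s)/\eta\le\ep_0$,
\begin{equation}\label{eq:sewing}
[R^n_{st}]_\eta\le Lx^{3\ga},\qquad[\Phi^n_{st}-\id]_\eta\le Cx^\ga\le\tfrac12 .
\end{equation}
\end{lemma}

\begin{proof}
We shall take $\ep_0\le\frac1{24}$ and $L\ep_0^{2\ga}\le1$. By Lemma \ref{lem:step}, the first bound then implies the second one, with $C$ independent of $L$, provided that $\ep_0$ is small enough.

We drop the index $n$ and argue by induction on the number of steps in $[s,t]$, \emph{for all $\eta$ simultaneously}. If there is at most one step, then $R_{st}=0$. Otherwise, choose a grid point $u$ such that $\al:=\frac{u-s}{t-s}$ and $\be:=1-\al$ lie in $[\frac13,\frac23]$. We have
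\begin{equation}\label{eq:split}
R_{st}=R_{su}+R_{ut}\circ\Phi_{su}+G+E_{sut},\qquad G:=\nu_{ut}\circ(\mu_{su}+R_{su})-\nu_{ut}\circ\mu_{su}.
\end{equation}
We use the induction hypothesis both with the full loss and with a proportional share of it:
$$[R_{su}]_\eta\le L(\al x)^{3\ga},\qquad[R_{ut}]_\eta\le L(\be x)^{3\ga},\qquad[R_{su}]_{\al\eta},\,[R_{ut}]_{\be\eta}\le Lx^{3\ga}.$$
Also, $\Psi:=\Phi_{su}-\id$ satisfies $[\Psi]_{\al\eta}\le Cx^\ga$.

Clearly $[R_{ut}\circ\Phi_{su}]_{0,\eta}\le L(\be x)^{3\ga}$. Since $\Phi_{su}(y+z)=\Phi_{su}(y)+z+\Delta_z\Psi(y)$, we may treat the increments $z$ and $\Delta_z\Psi(y)$ one after the other, and get
$$[R_{ut}\circ\Phi_{su}]_{1,\eta}\le[R_{ut}]_{1,\eta}+[R_{ut}]_{1,\be\eta}[\Psi]_{1,\al\eta}\le L(\be x)^{3\ga}+CLx^{4\ga}.$$

Next, $[G]_{0,\eta}\le[\nu_{ut}]_{1,\be\eta}[R_{su}]_{0,\al\eta}\le CLx^{4\ga}$. Let $a,r$ be the values of $\mu_{su},R_{su}$ at $y$, and $a',r'$ their values at $y+z$. Then
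$$\Delta_zG(y)=\Delta_{r'-r}\nu_{ut}(a'+r)+\Delta_{a'-a}\Delta_r\nu_{ut}(a),$$
and therefore
$$[G]_{1,\eta}\le[\nu_{ut}]_{1,\be\eta}[R_{su}]_{1,\al\eta}+[\nu_{ut}]_{2,\be\eta/2}\big(1+[\nu_{su}]_{1,\be\eta/2}\big)[R_{su}]_{0,\al\eta}\le CLx^{4\ga}.$$
Here Lemma \ref{lem:step} has been used with ratios at most $4x\le\frac16$.

Set $\kappa:=(\frac13)^{3\ga}+(\frac23)^{3\ga}<1$. Going back to (\ref{eq:split}), we find
$$[R_{st}]_\eta\le\big(\kappa L+C_0L\ep_0^\ga+C_0\big)\,x^{3\ga},$$
with $C_0$ independent of $L$. The induction closes if we choose $L=2C_0/(1-\kappa)$, and then $\ep_0$ small enough that $C_0\ep_0^\ga\le(1-\kappa)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flow}]
Call $[s,t]$ \emph{short} if $K(t-s)\le\ep_0/4$.

\smallskip\noindent
\textbf{Step 1: two consequences of the sewing lemma.} Let $\eta\le\frac14$ and $K(t-s)\le\ep_0\eta$. By (\ref{eq:sewing}), $[\Phi^n_{ut}]_{1,\eta}\le2$ for every grid point $u\in[s,t]$. For grid points $s=t_0<\dots<t_l=t$ and any $Y_0,\dots,Y_l\in\ce$, a telescopic sum gives
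\begin{equation}\label{eq:tele}
|Y_l-\Phi^n_{st}(Y_0)|_{\theta+\eta}\le2\sum\nolimits_k|Y_{k+1}-\Phi^n_{t_kt_{k+1}}(Y_k)|_\theta .
\end{equation}
Besides, $\Psi:=\Phi^n_{st}-\id$ satisfies $|\Delta_z\Psi|_{1/2+\eta}\le\|z\|_2$ and $|\Delta_z\Psi|_\eta\le1$. Since $\frac12=(1-2\eta)(\frac12+\eta)+2\eta\cdot\eta$, log-convexity yields
\begin{equation}\label{eq:holder}
\|\Delta_z\Phi^n_{st}(y)\|_2\le\|z\|_2+\|z\|_2^{1-2\eta}.
\end{equation}

\smallskip\noindent
\textbf{Step 2: convergence.} Let $[s,t]$ be short, with endpoints in $2^{-n}\mathbb Z$, and let $n'>n$. Apply (\ref{eq:tele}) to $\Phi^{n'}$, with $\theta=\eta=\frac14$, $t_k=s+k2^{-n}$ and $Y_k=\Phi^n_{st_k}(y)$. We obtain
$$\|\Phi^n_{st}(y)-\Phi^{n'}_{st}(y)\|_2\le2\sum\nolimits_k[R^{n'}_{t_kt_{k+1}}]_{0,1/4}\le2^{n+1}L\,(4K2^{-n})^{3\ga}.$$
As $3\ga>1$, the maps $\Phi^n_{st}$ converge uniformly on $\ce$ to a map $\Phi_{st}$. The flow property passes to the limit by (\ref{eq:holder}). Together with (\ref{eq:sewing}) and (\ref{eq:holder}), it shows that $(s,t)\mapsto\Phi_{st}$ is uniformly continuous for the uniform $L^2$ distance. So $\Phi$ extends to all short intervals by continuity, and then to all $s\le t$ by composition. By lower semicontinuity, (\ref{eq:sewing}) holds for $\Phi$ and $\Phi-\mu$ when $\eta\le\frac14$. Hence (\ref{eq:tele}) and (\ref{eq:holder}) hold for $\Phi$ as well, at arbitrary times.

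\smallskip\noindent
\textbf{Step 3: existence and uniqueness.} By (\ref{eq:sewing}) with $\eta=\frac14$, the path $t\mapsto\Phi_{st}(y)$ is a solution. If $Y$ is any solution and $[s,t]$ is short, apply (\ref{eq:tele}) with $\theta=\frac12$, $\eta=\frac14$ and $Y_k=Y_{t_k}$. The right-hand side tends to $0$ with the mesh, so $Y_t=\Phi_{st}(Y_s)$.

\smallskip\noindent
\textbf{Step 4: the bounds.} We take $C=4/\ep_0$. For (i), cut $[s,t]$ into at most $1+CKp(t-s)$ pieces on which (\ref{eq:sewing}) applies with loss $\frac1{4p}$. Assertion (ii) follows from (\ref{eq:sewing}) with loss $\eta/4$. For (iii), cut $[s,t]$ into $l=\lceil CK(t-s)\rceil$ equal pieces, and iterate (\ref{eq:holder}) with $\eta=K(t-s)/(l\ep_0)\le\frac14$. This gives the constant $2^l\le2\al^{-1}$ and the exponent $(1-2\eta)^l\ge e^{-4\eta l}=\al$.

\smallskip\noindent
\textbf{Step 5: inversion.} The reversed pair $(X_{1-t},\bx_{1-s,1-t})$ is $K$-rough, and its one-step maps are the $\mu_{vu}$ with $u\le v$. If $Y=\Phi_{s\cdot}(y)$, then
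$$Y_u-\mu_{vu}(Y_v)=\mu_{vu}(\mu_{uv}(Y_u))-\mu_{vu}(Y_v)-E_{uvu}(Y_u).$$
We know that $|Y_v-\mu_{uv}(Y_u)|_{1/4}=O(|v-u|^{3\ga})$. By Lemma \ref{lem:step} with $\eta=\frac14$, the right-hand side is thus $O(|v-u|^{3\ga})$ in $L^2$. So the time reversal of $Y$ solves the reversed equation, and the converse holds by symmetry. By uniqueness, the two flows are inverse to each other.
\end{proof}

\subsection{Approximation results}

\begin{theorem}\label{th:cont}
There exist $C_K,\be_K>0$, depending only on $K$, $V$ and $\ga$, such that the flows of any two $K$-rough paths at distance $\rho\le1$ satisfy
$$\sup_{s\le t}\ \sup_{y\in\ce}\ \|\Phi_{st}(y)-\tilde\Phi_{st}(y)\|_2\le C_K\,\rho^{\be_K}.$$
\end{theorem}

\begin{proof}
Since words are unitary, $\|\mu_{uv}(y)-\tilde\mu_{uv}(y)\|_2\le C\rho$ for all $u\le v$ and $y$. Cut a short interval $[s,t]$ into $l$ equal pieces, and apply (\ref{eq:tele}) to $Y_k=\tilde\Phi_{st_k}(y)$. Using (\ref{eq:sewing}) for both flows, we get
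$$|\Phi_{st}(y)-\tilde\Phi_{st}(y)|_{3/4}\le Cl\,(\rho+l^{-3\ga})\le C\rho^{1-1/(3\ga)}\qquad\text{for }l=\lceil\rho^{-1/(3\ga)}\rceil .$$
The same difference is at most $1$ in the norm $|\cdot|_{1/4}$. Its $L^2$ norm is therefore at most $C\rho^{\be}$, with $\be=\frac12(1-\frac1{3\ga})$. A general interval is a union of at most $1+4K/\ep_0$ short ones. By (\ref{eq:holder}), the errors at their successive endpoints satisfy $e_0=0$ and $e_{k+1}\le e_k+e_k^{1/2}+C\rho^\be$, which concludes the proof.
\end{proof}

\section{Applications}\label{sec:appli}

\subsection{The free and $q$-Brownian motions}
Fix $q\in(-1,1)$ and a real Hilbert space $\ch$. On the $q$-Fock space over $\ch$, let $\ell(e)$ and $r(e)$ be the left and right creation operators. The variables $X(e):=\ell(e)+\ell(e)^*$ generate a von Neumann algebra $\Gamma_q(\ch)$, on which the vacuum state is a faithful trace. Its $L^2$ space is the Fock space, and right multiplication by $X(f)$ is $R(f):=r(f)+r(f)^*$. Let $\Theta$ be the multiplication by $q^n$ on tensors of length $n$. We need three known facts \cite{BoS,BKS}.

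\smallskip\noindent
(a) $\ell(e)^*R(f)-R(f)\ell(e)^*=\langle e,f\rangle\,\Theta$, as one reads on the formula for $\ell(e)^*$.

\smallskip\noindent
(b) If $(e_j)$ is orthonormal, then $\|\sum_j\ell(e_j)\ell(e_j)^*\|\le c_q:=(1-|q|)^{-1}$. This restates the inequality $P_q^{(n+1)}\le c_q\,(1\otimes P_q^{(n)})$ between $q$-symmetrizers. In particular $\|X(e)\|\le2c_q^{1/2}\|e\|$.

\smallskip\noindent
(c) $\Theta$ is the second quantization of $q\,\id_\ch$. It is unital, completely positive and trace-preserving, hence a contraction of every $L^p$.

\smallskip

Assume that $\ch\supset L^2([0,1];\R^d)$, and write $1^i_{st}$ for the indicator of $[s,t]$ placed in the $i$-th coordinate. Then $X^i_t:=X(1^i_{0t})$ is a $d$-dimensional $q$-Brownian motion, the free one if $q=0$. Let $X^D$ be its linear interpolation along a partition $D$ of $[0,1]$ with mesh $|D|$.

\begin{theorem}\label{th:q}
Let $\ca=\Gamma_q(\ch)$. There exist $K=K(q,\ga)$ and an area $\bx$ above $X$ such that $(X,\bx)$ and all the $X^D$ are $K$-rough, and $\rho(X^D,X)\le C_q|D|^{1/2}$.

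Consequently, (\ref{eq:main}) generates a flow $\Phi$ of homeomorphisms of $\ce$ with all the properties of Theorem \ref{th:flow}. For some $C,\be>0$, the flows $\Phi^D$ of the ordinary equations driven by $X^D$ satisfy
$$\sup_{s\le t}\ \sup_{y\in\ce}\|\Phi^D_{st}(y)-\Phi_{st}(y)\|_2\le C|D|^\be .$$
\end{theorem}

\begin{proof}
For a finite-rank tensor $k=\sum_js_j\,e_j\otimes f_j\in\ch\otimes\ch$, set
$$T_k[b]:=\sum\nolimits_js_j\big(X(e_j)\,b\,X(f_j)-\langle e_j,f_j\rangle\,\Theta b\big).$$
This is linear in $k$, so we may assume that $(e_j)$ and $(f_j)$ are orthonormal and that $s_1\ge s_2\ge\dots$ are the singular values of $k$. By (a), $T_k=S+S^*$ on $L^2$, where $S=\sum_js_j\ell(e_j)R(f_j)$. The operator Cauchy--Schwarz inequality and (b) give
\begin{equation}\label{eq:T2}
\|T_k\|_{2\to2}\le4c_q\|k\|_\hs ,
\end{equation}
so the definition extends to all Hilbert--Schmidt tensors. On $L^1$ and on $\ca$, the norm of $T_k$ is at most $5c_q\sum_js_j$.

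Suppose that $s_j\le h/j$ for all $j$. The part of $k$ with $2^n\le j<2^{n+1}$ has trace norm at most $h$ and Hilbert--Schmidt norm at most $h2^{-n/2}$. Applying (\ref{eq:RT}) to each such part, we get
\begin{equation}\label{eq:Tp}
\|T_k\|_{p\to p}\le5c_qh\sum\nolimits_{n\ge0}2^{-n/p^*}\le Cc_q\,p^*h .
\end{equation}

For $s\le t$, let $k^{ij}_{st}$ be the indicator of the triangle $\{s<v<u<t\}$, placed in the coordinates $(i,j)$. It is the kernel of a Volterra operator, whose singular values are $\frac{2(t-s)}{\pi(2n-1)}\le\frac{t-s}n$. Let $\Pi$ be the orthogonal projection onto the step functions subordinate to $D$. Then $X^{D,i}_{st}=X(\Pi1^i_{st})$. Testing against step functions, we see that
$$\int_s^t\Pi1^i_{su}\otimes d_u\big(\Pi1^j_{su}\big)=(\Pi\otimes\Pi)k^{ij}_{st},$$
and the trace of this tensor is $\frac12\delta_{ij}\|\Pi1^i_{st}\|^2$. The area of $X^D$ is therefore
$$\bx^{D,ij}_{st}=T_{(\Pi\otimes\Pi)k^{ij}_{st}}+\tfrac12\delta_{ij}\|\Pi1^i_{st}\|^2\,\Theta .$$
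Compression does not increase singular values. So (\ref{eq:Tp}) gives $\|\bx^D_{st}\|_{p\to p}\le Cc_qp^*(t-s)$, while $\|X^D_{st}\|^2\le4c_q(t-s)$. The paths $X^D$ are thus $K$-rough, with $K$ independent of $D$.

Finally, define $\bx^{ij}_{st}:=T_{k^{ij}_{st}}+\frac12\delta_{ij}(t-s)\Theta$. The functions $k^{ij}_{st}$ and $(\Pi\otimes\Pi)k^{ij}_{st}$ take values in $[0,1]$. They differ only on the cells of $D\times D$ that meet the boundary of the triangle, and these have total area $O(|D|)$. Similarly, $\|1^i_{st}-\Pi1^i_{st}\|^2\le2|D|$. By (\ref{eq:T2}), $\rho(X^D,X)\le C_q|D|^{1/2}$, and so the limit is $K$-rough. Theorems \ref{th:flow} and \ref{th:cont} give the remaining assertions.
\end{proof}

\begin{remark}
In the adapted situation of \cite{DS}, the same approximations converge in operator norm to the Stratonovich solution constructed there. The flow $\Phi$ therefore extends that solution to all initial conditions.
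\end{remark}

\subsection{The Hermitian Brownian motion}
Now let $\ca=M_N(\mathbb C)$, with the normalized trace $\tr$. Let $X^1,\dots,X^d$ be independent Hermitian Brownian motions with $\mathbb E\tr(X^i_t)^2=t$. A dyadic interval has \emph{level} $n$ if its length is $2^{-n}$. We denote by $X^{(n)}$ the linear interpolation of $X$ at level $n$, and by $\bx^{(n)}$ and $\Phi^{(n)}$ its area and its flow.

\begin{theorem}\label{th:matrix}
There exist $K,C$, depending only on $d$ and $\ga$, with the following property. For every $N\ge1$, with probability at least $1-e^{-N}$, the paths $X^{(n)}$ are $K$-rough and converge to a $K$-rough path above $X$, with $\rho(X^{(n)},X)\le C2^{-\ga n}$.

On this event, the Stratonovich flow $\Phi$ of (\ref{eq:main}) satisfies the bounds of Theorem \ref{th:flow}, and
\begin{equation}\label{eq:WZN}
\sup_{s\le t}\ \sup_{y\in\ce}\|\Phi^{(n)}_{st}(y)-\Phi_{st}(y)\|_2\le C'2^{-\be n}\qquad\text{for all }n,
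\end{equation}
where $C',\be>0$ do not depend on $N$.
\end{theorem}

We use a moment estimate which is essentially that of Pisier \cite{pisier}; a similar computation appears in \cite[Section 3]{DS}.

\begin{lemma}\label{lem:gue}
Let $G,G_1,G_1',\dots,G_r,G_r'$ be independent copies of $X^1_1$, and set $T[b]:=\sum_jG_jbG'_j$. There is a universal constant $C_0$ such that, for every integer $k\ge1$,
$$\mathbb E\|G\|^{2k}\le\big(C_0(1+k/N)\big)^k,\qquad\mathbb E\|T\|_{2\to2}^{2k}\le N^2r^k\big(C_0(1+k/N)\big)^{2k}.$$
\end{lemma}

\begin{proof}
The first bound follows from the standard net estimate $\mathbb P(\|G\|>u)\le e^{CN-cNu^2}$. Set $m_k:=\mathbb E\tr G^{2k}$. By Wick's formula, $0\le\mathbb E\tr(G_{j_1}\cdots G_{j_{2k}})\le m_k$. The sum of these moments over all indices is $\mathbb E\tr(\sum_jG_j)^{2k}=r^km_k$. Since $T$ is self-adjoint on $L^2$,
$$\mathbb E\|T\|_{2\to2}^{2k}\le\mathbb E\operatorname{Tr}T^{2k}=N^2\sum_{j_1,\dots,j_{2k}}\mathbb E\tr(G_{j_1}\cdots G_{j_{2k}})\,\mathbb E\tr(G'_{j_{2k}}\cdots G'_{j_1})\le N^2r^km_k^2.\qedhere$$
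\end{proof}

\begin{proof}[Proof of Theorem \ref{th:matrix}]
\textbf{Step 1: the event.} Let $I$ be a dyadic interval of level $l\le n$, and set $D^n_I:=\bx^{(n+1)}_I-\bx^{(n)}_I$. A direct computation gives
\begin{equation}\label{eq:D}
D^{n,ij}_I[b]=\frac12\sum\nolimits_{J}\big(X^i_{J'}\,b\,X^j_{J''}-X^i_{J''}\,b\,X^j_{J'}\big),
\end{equation}
where $J$ runs over the $2^{n-l}$ intervals of level $n$ in $I$, and $J',J''$ are the halves of $J$. Set $M_n:=M(1+n/N)$. We consider the event that, for all $l\le n$ and all $I$ of level $l$,
\begin{equation}\label{eq:event}
\|X_I\|^2\le M_l2^{-l},\qquad\|D^n_I\|_{2\to2}\le M_n2^{-(n+l)/2}.
\end{equation}
Up to the factor $2^{-n-2}$, (\ref{eq:D}) is the difference of two operators $T$ as in Lemma \ref{lem:gue}. Counted componentwise, at most $Cd^22^n$ of the conditions involve $M_n$. Take $k=N+n$ in the lemma, and $M=C\la^2$ with $\la\ge2$. By Markov's inequality, each of these conditions fails with probability at most $2N^2\la^{-2(N+n)}$. For $\la=\la(d)$ large, the total probability of failure is at most $e^{-N}$. From now on we assume (\ref{eq:event}), and constants depend only on $d$ and $\ga$.

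\smallskip\noindent
\textbf{Step 2: dyadic intervals.} By (\ref{eq:D}) and (\ref{eq:event}), the norm of $D^n_I$ on $L^1$ and on $\ca$ is at most $M_n2^{-l}$. Hence $\|D^n_I\|_{p\to p}\le M_n2^{-l}2^{-(n-l)/p^*}$ by (\ref{eq:RT}). For $k\le l$ we have $\bx^{(k)}_I[b]=\frac12X^{(k)}_IbX^{(k)}_I$ and $\|X^{(k)}_I\|^2\le M_l2^{-l}$. Summing over $n$, we obtain, for every $k$,
$$\|X^{(k)}_I\|\le C|I|^\ga,\qquad\|\bx^{(k)}_I\|_{p\to p}\le C\,p^*|I|\,\Big(1+\frac{l+p^*}N\Big).$$
Assume that $x:=p^*|I|\le1$, and note that $l\le p^*+\log_2(1/x)$. If $p^*\le2N$, the last factor is at most $5+\log_2(1/x)$, whence
\begin{equation}\label{eq:dyadic}
\|\bx^{(k)}_I\|_{p\to p}\le C(p^*|I|)^{2\ga}.
\end{equation}
If $p^*>2N$, choose $p_0$ on the same side of $2$ as $p$, with $p_0^*=2N$. On $M_N(\mathbb C)$, the norms $\|\cdot\|_p$ and $\|\cdot\|_{p_0}$ differ by a factor of at most $N^{1/(2N)}\le2$. So (\ref{eq:dyadic}) follows from the case of $p_0$.

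\smallskip\noindent
\textbf{Step 3: general intervals.} An interval $[s,t]$ with dyadic endpoints is a union of non-overlapping dyadic intervals $I$, with at most two of each level. By Chen's identity, if $p^*(t-s)\le1$,
$$\|\bx^{(k)}_{st}\|_{p\to p}\le\sum\nolimits_I\|\bx^{(k)}_I\|_{p\to p}+\Big(\sum\nolimits_I\|X^{(k)}_I\|\Big)^2\le C\big(p^*(t-s)\big)^{2\ga}.$$
Likewise $\|X^{(k)}_{st}\|\le C(t-s)^\ga$. These bounds extend to all times by continuity, so the $X^{(k)}$ are $K$-rough.

It remains to show that $\rho(X^{(n)},X^{(n+1)})\le C2^{-\ga n}$. This is clear for the increments. For the areas, Chen's identity reduces it to intervals $[0,t]$. Let $t'$ be the last point of $2^{-n}\mathbb Z$ in $[0,t]$. Then $\bx^{(n+1)}_{0t'}-\bx^{(n)}_{0t'}$ is a sum of operators $D^n_I$, with at most one $I$ of each level, so its norm on $L^2$ is at most $C(1+n)2^{-n/2}$. The terms that Chen's identity adds on $[t',t]$ are $O(2^{-\ga n})$. Theorems \ref{th:flow} and \ref{th:cont} now apply, and the classical Wong--Zakai theorem identifies $\Phi$ with the Stratonovich flow.
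\end{proof}

As the estimates are uniform, they allow us to let $N\to\infty$ with initial conditions that depend arbitrarily on the noise. We restore the index $N$ in the notation.

\begin{corollary}
Almost surely, the following holds. Let $y^N$ be any $m$-tuples of Hermitian matrices with $\sup_N\|y^N\|<\infty$. Assume that, along a subsequence, the joint moments of $(X^N,y^N)$ converge to those of a family $(X,y)$ generating $(\ca,\vp)$. Then the dyadic interpolations of $X$ converge to a $K$-rough path in $\ca$. Along the subsequence, for every word $w$ and every $t$,
$$\tr w\big(\Phi^N_{0t}(y^N)\big)\longrightarrow\vp\big(w(\Phi_{0t}(y))\big).$$
\end{corollary}

\begin{proof}
By the Borel--Cantelli lemma, (\ref{eq:event}) holds for all large $N$. If $b$ is a polynomial in $(X,y)$, so is $\bx^{(n)}_{st}[b]$, and the $L^p$ norms of polynomials converge for $p<\infty$. By density, the bounds on $X^{(n)}$, $\bx^{(n)}$ and $\rho(X^{(n)},X^{(n+1)})$ therefore hold in $\ca$. For fixed $n$, Euler's scheme and the exponential series approximate $w(\Phi^{(n)}_{0t}(y))$ in operator norm by polynomials in $(X,y)$, uniformly in $N$. So the convergence holds with $\Phi^{(n)}$ in place of $\Phi$, and Theorem \ref{th:cont} lets us exchange the two limits.
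\end{proof}

\section{Limits of the pathwise approach}\label{sec:limits}

Let $\ch$ be the closed span of vectors $(h_t)_{t\in\R}$ with $\langle h_s,h_t\rangle=\frac12(|s|^{2H}+|t|^{2H}-|t-s|^{2H})$, and take $q=0$. Then $X_t:=X(h_t)$ is a free fractional Brownian motion of index $H$, and it generates $\ca:=\Gamma_0(\ch)$. As before, $X^{(n)}$ is its dyadic interpolation on $[0,1]$ and $\Phi^{(n)}$ is the corresponding flow.

\begin{theorem}\label{th:loss}
Let $H=\frac12$. There exist a smooth vector field and a norm-bounded set $B\subset\ca_{sa}^m$ such that, for every $t\in(0,1]$:

\smallskip\noindent
(i) $\Phi_{0t}(y)\notin\ca^m$ for some $y\in B$;

\smallskip\noindent
(ii) if $\Phi_{0t}$ is Lipschitz on $B$ from $|\cdot|_\theta$ to $|\cdot|_{\theta+\eta}$, then $\eta\ge t/2$;

\smallskip\noindent
(iii) if $\Phi_{0t}$ is $\al$-H\"older on $B$ for the $L^2$ norm, then $\al\le1/(1+t)$.
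\end{theorem}

\begin{theorem}\label{th:fbm}
Let $H\in(\frac14,\frac12)$. There exist a smooth vector field, driven by $(t,X_t)$, and an initial condition $y\in\ca_{sa}^m$ such that the law of one component of $\Phi^{(n)}_{01}(y)$ does not converge weakly as $n\to\infty$.
\end{theorem}

For $H>\frac12$, Young's theory applies in the Banach space $\ca_{sa}^m$ (see \cite{lyons}). For $H\le\frac14$, the approximations of $\int X\,dX$ already diverge \cite{DSf}. With Theorems \ref{th:q} and \ref{th:fbm}, we conclude that \emph{the dyadic Wong--Zakai approximations converge in $L^2$, for all smooth systems and all bounded initial conditions, if and only if $H\ge\frac12$.}

\subsection{Anticipating elements with a large area}
Let $H\in(\frac14,\frac12]$. Both theorems rely on bounded elements $b$ for which $\int Xb\,dX$ is a large multiple of a small projection, up to a bounded error. For $H=\frac12$, the mechanism is that of the classical logarithmic growth of the triangular truncation \cite{KP}. In this subsection, constants depend only on $H$.

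In the harmonizable representation, $h_t(\xi)=c_H(e^{\imath t\xi}-1)|\xi|^{-H-1/2}$. Hence every compactly supported Lipschitz function $g$ with $g(0)=0$ can be written as $g(t)=\langle h_t,g^\flat\rangle$, where $g^\flat\in\ch$ is linear in $g$ and
\begin{equation}\label{eq:CM}
\|g^\flat\|^2\le C\int|\xi|^{2H+1}|\hat g(\xi)|^2\,d\xi\le C\,\|g\|_{L^2(\R)}^{1-2H}\,\|g'\|_{L^2(\R)}^{1+2H}.
\end{equation}
Let $\ch_0$ be the closed span of $(h_t)_{t\in[0,1]}$. Functions supported in $[2,3]$ show that $\ch_0^\perp$ is infinite-dimensional. So $\cb:=\Gamma_0(\ch_0^\perp)\subset\ca$ is a II$_1$ factor. On the full Fock space we have
\begin{equation}\label{eq:free}
\ell(h)^*\,c\,\ell(h')=\vp(c)\langle h,h'\rangle\qquad(c\in\cb,\ h,h'\in\ch_0),
\end{equation}
as one checks on normally ordered monomials in the operators $\ell(e),\ell(e)^*$, $e\in\ch_0^\perp$.

For a dyadic interval $J\subset[0,1]$, let $J'$ be its left half, and let $\tau_J$ be the symmetric tent function of height $|J|^H$ on $J$. Let $u_J$ and $v_J$ be the projections of $-\tau_J^\flat$ and $\tau_{J'}^\flat$ onto $\ch_0$. We consider a family $\cj$ of $r$ distinct dyadic intervals, \emph{all of the same level if $H<\frac12$}. Then
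\begin{equation}\label{eq:bessel}
\Big\|\sum\nolimits_{J\in\cj}a_Ju_J\Big\|^2+\Big\|\sum\nolimits_{J\in\cj}a_Jv_J\Big\|^2\le C\sum\nolimits_{J\in\cj}a_J^2 .
\end{equation}
This follows from (\ref{eq:CM}): tents of the same level do not overlap, and for $H=\frac12$ only their derivatives matter, which are orthogonal Haar functions.

Let $\tau^{(n)}_J$ be the interpolation of $\tau_J$ at level $n$. If $J$ has level $k$, then $\tau_{J'}^{(n)}=0$ for $n\le k+1$. For $n\ge k+2$, both $\tau_J$ and $\tau_{J'}$ coincide with their interpolations, and
\begin{equation}\label{eq:tent}
-\int\tau_J\,d\tau_{J'}=\int\tau_{J'}\,d\tau_J=2^{-1-H}|J|^{2H}.
\end{equation}

\begin{lemma}\label{lem:bad}
Let $P,Q\in\cb$ be projections with $\vp(P)\le r^{-2}$, and set
$$b:=\sum\nolimits_{J\in\cj}Q\,X(u_J)\,P\,X(v_J)\,Q .$$
Then $\|b\|\le C_1$. Moreover, for every $n$ and every $\chi:[0,1]\to[0,1]$ of total variation at most $2$,
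$$\Big\|\int_0^1\chi\,X^{(n)}\,b\,dX^{(n)}-\vp(Q)^2\Lambda_nP\Big\|\le C_1,\qquad\Lambda_n:=-\sum_{J\in\cj}\int_0^1\chi\,\tau^{(n)}_J\,d\tau^{(n)}_{J'} .$$
The constant $C_1$ depends only on $H$.
\end{lemma}

\begin{proof}
By (\ref{eq:free}), $\|P\ell(h)\|=\vp(P)^{1/2}\|h\|\le\|h\|/r$ for $h\in\ch_0$. Expand $X=\ell+\ell^*$ in the definition of $b$. The sum $\sum_J\ell(u_J)P\ell(v_J)^*$ is bounded by (\ref{eq:bessel}). Each of the other $3r$ terms contains $P\ell(v_J)$ or $\ell(u_J)^*P$. Thus $\|b\|\le C$.

Let $k_t:=\int_0^th^{(n)}\otimes dh^{(n)}$, so that $\operatorname{Tr}k_t=\frac12\|h^{(n)}_t\|^2\le\frac12$. We have $\|k_t\|_\hs^2=\mathbb E(\int_0^tB^{(n)}d\tilde B^{(n)})^2$, where $B,\tilde B$ are independent classical fractional Brownian motions. Since $H>\frac14$, this is bounded uniformly in $n$ and $t$ (see \cite{CQ} and \cite[Chapter 15]{FV}). After an integration by parts, $k:=\int_0^1\chi\,dk_t$ therefore satisfies $\|k\|_\hs+|\operatorname{Tr}k|\le C$.

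Write $k=\sum_ie_i\otimes f_i=\sum_if_i'\otimes e_i$, with $(e_i)$ a finite orthonormal family in $\ch_0$. The integral to be estimated is
$$\sum\nolimits_iX(e_i)\,b\,X(f_i)=\sum\nolimits_i\ell(e_i)\,b\,X(f_i)+\sum\nolimits_i\ell(f_i')^*\,b\,\ell(e_i)^*+\sum\nolimits_i\ell(e_i)^*\,b\,\ell(f_i).$$
As $\sum_i\ell(e_i)\ell(e_i)^*\le1$, the first two sums have norm at most $2\|b\|\|k\|_\hs$. For the third one, fix $J$ and write $u=u_J$, $v=v_J$. By (\ref{eq:free}),
\begin{align*}
\ell(e_i)^*QX(u)P&=\vp(Q)\langle e_i,u\rangle P+\ell(e_i)^*Q\,\ell(u)^*P,\\
PX(v)Q\,\ell(f_i)&=\vp(Q)\langle v,f_i\rangle P+P\ell(v)\,Q\,\ell(f_i).
\end{align*}
Multiply these identities and sum over $i$. The product of the first terms gives $\vp(Q)^2\langle k,u\otimes v\rangle P$. One cross term equals $\vp(Q)P\ell(v)Q\,\ell(\sum_i\langle e_i,u\rangle f_i)$, whose norm is at most $C\|k\|_\hs/r$, and the other one is similar. By (\ref{eq:free}), the product of the last terms gives $\vp(P)\vp(Q)\langle u,v\rangle\operatorname{Tr}k=O(r^{-2})$. It remains to sum over $J$, noting that $\sum_J\langle k,u_J\otimes v_J\rangle=\Lambda_n$.
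\end{proof}

In the systems below, we use the following conventions. Any fixed element of $\ca$ can be stored in the initial condition, as one or two components with zero differential. The paths $X_t$ and $t$ can be included among the components. A component whose norm stays below some $R$ may appear as a factor in the vector field: it stands for its image under a function in $C_c^\infty(\R)$ equal to the identity on $[-R,R]$. All our systems then fit Definition \ref{def:field}.

\subsection{The free Brownian case}

\begin{proof}[Proof of Theorem \ref{th:loss}]
Choose $\psi\in C_c^\infty(\R)$ equal to $(e^x-1)/x$ on $[-2C_1,2C_1]$, and write $\psi(x)=\int e^{\imath\xi x}\sigma(d\xi)$. Thus $\psi(\ad U)[a]=\int e^{\imath\xi U}ae^{-\imath\xi U}\sigma(d\xi)$. With stored elements $P$ and $b$, consider
$$dU=\re\,(P\,X\,b\,dX\,P),\qquad dZ=2\re\big(\psi(\ad U)[dU]\,Z\big).$$
Let $B$ be the set of initial conditions with $X_0=U_0=0$, $\|b\|\le C_1$, $\|P\|\le1$ and $\|Z_0\|\le1$.

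Given $L\ge1$, apply Lemma \ref{lem:bad} to the family of all dyadic intervals of level less than $L$, with $Q=1$, $\vp(P)=4^{-L}$ and $\chi=1_{[0,s]}$. By (\ref{eq:tent}), for $n>L$ the level $k$ contributes $2^{-3/2}s+O(2^{-k})$. So $\Lambda_n=\Lambda(s)$ does not depend on $n>L$, and
$$|\Lambda(s)-2^{-3/2}Ls|\le C_2 .$$

In particular, these elements $b$ are uniformly bounded, whereas $\|\re\bx_{0t}[b]\|\to\infty$ with $L$. The real-linear map $b\mapsto\re\bx_{0t}[b]$ is continuous from $\ca$ to $L^2$. By the closed graph theorem, it does not take all its values in $\ca$. Storing $1$ in place of $P$, we have $U_t=\re\bx_{0t}[b]$, and (i) follows.

Now keep $P$ and $b$ as in the lemma, and drive the system by $X^{(n)}$, $n>L$. Then $U_s\in P\ca P$ and $\|U_s-\Lambda(s)P\|\le C_1$. Hence $\ad U_s$ is self-adjoint with norm at most $2C_1$ on $L^2(P\ca P)$, and Duhamel's formula gives $\frac d{ds}e^{U_s}=\psi(\ad U_s)[\dot U_s]\,e^{U_s}$. Set $\ep:=\exp(-Lt/\sqrt2-2C_1-2C_2)$. On $[0,t]$, the path $Z_s=\ep\,e^{U_s}Pe^{U_s}$ has norm at most $1$, so it is the solution starting from $\ep P$. It satisfies $Z_t\ge cP$ with $c=e^{-4C_1-4C_2}$, and this persists as $n\to\infty$. The solution starting from $Z_0=0$ vanishes.

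Since $1/\sqrt2>\log2$, we have $\ep\le2^{-Lt}$. We have thus found $y,y'\in B$ such that, for all $\theta,\theta'\in[0,1]$,
$$|y-y'|_\theta\le2^{-L(t+2\theta)},\qquad|\Phi_{0t}(y)-\Phi_{0t}(y')|_{\theta'}\ge c\,2^{-2L\theta'}.$$
Letting $L\to\infty$ gives (ii) and (iii).
\end{proof}

\subsection{The fractional case}
When $H<\frac12$, the area in Lemma \ref{lem:bad} grows like a power of $r$. We use this to run infinitely many switches in finite time, each taking the state opposite to that of the previous one. The approximation $X^{(n)}$ activates only finitely many switches, and the final state records the parity of $n$.

\begin{proof}[Proof of Theorem \ref{th:fbm}]
\textbf{Step 1: the data.} The index $k$ runs over the integers $k\ge k_0$, where $k_0$ is large. Let $I_k:=[\frac1{k+1},\frac1k]$. Let $\chi_k$ be the rescaling to $I_k$ of a fixed smooth bump with values in $[0,1]$ and total variation $2$, equal to $1$ on the middle third. Let $\cj_k$ be the family of intervals of level $k$ contained in this middle third. Its cardinality $r_k$ satisfies $c\,2^kk^{-2}\le r_k\le2^k$.

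In the factor $\cb$, choose mutually orthogonal projections $P_k$ of trace $4^{-k}$, and mutually orthogonal projections $Q_k$ of trace $k^{-2}$. Choose also partial isometries $w_{k,1},\dots,w_{k,4}$ such that
$$w_{k,i}^*w_{k,i}=P_{k+1},\qquad\sum\nolimits_iw_{k,i}w_{k,i}^*=P_k,$$
and set $w_i:=\sum_kw_{k,i}$, which is again a partial isometry. Let $b_k$ be the element of Lemma \ref{lem:bad} for $(\cj_k,P_k,Q_k)$. Define
$$\la_k:=k^{-4}r_k\,2^{-1-H-2Hk}\ge c\,k^{-6}2^{(1-2H)k},\qquad G^n_k:=\frac1{\la_k}P_k\Big(\int_0^1\chi_kX^{(n)}b_k\,dX^{(n)}\Big)P_k .$$
By Lemma \ref{lem:bad} and (\ref{eq:tent}), we can fix $k_0$ so large that, for all $k\ge k_0$,
\begin{equation}\label{eq:onoff}
\|G^n_k-P_k\|\le\tfrac14\ \ \text{if }k\le n-2,\qquad\|G^n_k\|\le\tfrac14\ \ \text{if }k\ge n-1 .
\end{equation}

\smallskip\noindent
\textbf{Step 2: the equation.} Let $f\in C_c^\infty(\R;[0,1])$ vanish on $[-\frac14,\frac14]$ and equal $1$ on $[\frac34,\frac54]$. Consider
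\begin{equation}\label{eq:switch}
dZ=\sum_k\frac{\chi_k(t)}{\la_k}\,\re\Big(P_k\,X\,b_k\,dX\,P_k\Big(1-\sum_{i=1}^4w_if(Z)w_i^*\Big)\Big),\qquad Z_0=0 .
\end{equation}
This is a smooth system with finitely many bounded components. Indeed, store the $w_i$, together with
$$a:=\sum\nolimits_kP_k/k,\qquad a':=\sum\nolimits_kQ_k/k,\qquad b:=\sum\nolimits_kb_k .$$
The last sum is bounded because $b_k\in Q_k\ca Q_k$. If $g_k$ is a bump centred at $1/k$, of width a small multiple of $k^{-2}$, then $P_k=g_k(a)$ and $b_k=g_k(a')\,b\,g_k(a')$. Each moment of the Fourier transforms of $g_k$ and $\chi_k$ grows polynomially in $k$, while $\la_k$ grows exponentially. The sum over $k$ therefore produces finitely many terms (\ref{eq:field}), whose measures have moments of all orders.

\smallskip\noindent
\textbf{Step 3: the approximations.} Drive (\ref{eq:switch}) by $X^{(n)}$. Its right-hand side is Lipschitz in $Z$ and preserves the closed subspace $\bigoplus_kP_kL^2_{sa}P_k$, so the solution stays in this subspace. The $k$-th block moves only during $I_k$, and $I_{k+1}$ precedes $I_k$. The blocks $Z^k$ at time $1$ thus satisfy
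$$Z^k=\re\Big(G^n_k\Big(P_k-\sum\nolimits_iw_{k,i}f(Z^{k+1})w_{k,i}^*\Big)\Big).$$
The inner factor lies between $0$ and $P_k$. For $k\ge n-1$, (\ref{eq:onoff}) gives $\|Z^k\|\le\frac14$, so $f(Z^k)=0$. For $k\le n-2$, there are two cases:
\begin{itemize}
\item if $f(Z^{k+1})=0$, then $\|Z^k-P_k\|\le\frac14$ and $f(Z^k)=P_k$;
\item if $f(Z^{k+1})=P_{k+1}$, then $Z^k=0$ and $f(Z^k)=0$.
\end{itemize}
By downward induction on $k$,
$$\vp\big(f(Z_1)\big)=\sum_{k_0\le k\le n-2,\ \ k\equiv n\ (\mathrm{mod}\ 2)}4^{-k}.$$
According to the parity of $n$, this tends to $\frac{16}{15}4^{-k_0}$ or to $\frac4{15}4^{-k_0}$. The law of $Z_1$ does not converge.
\end{proof}

\begin{remark}
It follows that (\ref{eq:WZN}) has no analogue for the Hermitian fractional Brownian motion with $H\in(\frac14,\frac12)$. Indeed, in the above example $\|\Phi^{(n)}_{01}(y)-\Phi^{(n+1)}_{01}(y)\|_2>c>0$ for all large $n$. For fixed $n$ both maps are Lipschitz, so $y$ may be replaced by a tuple of self-adjoint polynomials in $X$. By Voiculescu's asymptotic freeness theorem \cite{voiculescu}, the same lower bound holds for $N\times N$ matrices, with probability tending to $1$ as $N\to\infty$.
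\end{remark}

\subsection{Open problems}
For the free Brownian system of Theorem \ref{th:loss}, the best H\"older exponent of $\Phi_{0t}$ lies between $e^{-Ct}$ and $1/(1+t)$. Its distance to $1$ is thus of exact order $t$, but we have not determined its behaviour on long time intervals. Besides, our counterexamples are systems. We do not know whether the same phenomena occur for a single equation of the form (\ref{eq:intro}).

\end{document}
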